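# Integrable Flows on the Line with Bounded Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that every equation of the KdV hierarchy, and the defocusing cubic Schrödinger equation, has a unique global solution for every initial function on the line which is bounded together with all its derivatives. No decay, periodicity, smallness or spectral condition is assumed. The solutions stay bounded in space with all derivatives, and the bounds grow more slowly than any power of time. We control a uniform symbol and a reflection coefficient separately, and join the two by a trace formula.

**Contents:**

1. Introduction
2. Uniform Symbols and the KdV Hierarchy
3. From Symbols to Weyl Functions
4. Transport of the Reflection Coefficient
5. Moments and the A Priori Estimate
6. The Defocusing Cubic Schrödinger Equation
7. Global Flows on the Space of Bounded Smooth Functions

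## 1. Introduction

On the circle, the KdV equation $q_t=-q_{xxx}+6qq_x$ is a Hamiltonian system on a coadjoint orbit of a group of pseudodifferential operators [Ad], and its smooth solutions exist for all time. On the line, the phase space corresponding to bounded geometry is the space $\mathcal B$ of smooth functions with all derivatives bounded. The algebraic structure survives there, but the analysis meets two obstacles. The conserved integrals diverge, and waves of high frequency arrive from arbitrarily far away in arbitrarily short time.

This leaves the question whether every $q_0\in\mathcal B$ has a global solution in $\mathcal B$. The Cauchy problem for general bounded data is raised in [DZZ]. For almost periodic data it is the existence part of a problem of Deift [De]. The same question for the cubic Schrödinger equation is discussed by Dodson, Soffer and Spencer [DSS].

Local solutions were obtained by Tsugawa [Ts] for quasi-periodic data and by Zhao [Zh] for sufficiently regular bounded data. Global results under spectral, smallness or limit periodicity assumptions include [Ma], [Eg], [DG], [BDGL], [EVY] and [Oh]. Chapouto, Killip and Vişan [CKV] proved that bounded solutions of KdV are unique, and that rough data can lose almost periodicity. The closest work is that of Kotani [Ko]. He constructs the KdV flows on a class defined by the behaviour of the Weyl functions near the positive axis, and this class contains the smooth ergodic potentials. To our knowledge it has remained open whether all of $\mathcal B$ is admissible, and whether the solutions stay bounded in $x$, even for large quasi-periodic data.

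We answer both questions affirmatively for the whole hierarchy, with the estimate

$$\sup_x|\partial_x^lq(x,t)|\le C_{l,\varepsilon}(1+|t|)^{\varepsilon}\qquad(l\ge0,\ \varepsilon>0).$$

The same holds for the defocusing cubic Schrödinger equation. The full statement is Theorem 7.3.

The plan resembles that of Eichhorn and Schmid [ES], who constructed groups of Fourier integral operators on open manifolds with the coadjoint orbit method in view. They do not study a Cauchy problem. Their method is to admit only uniformly bounded symbols, to cut the calculus off at a finite order, and to place the object of interest in the middle of an exact sequence. The two ends are handled separately. They are linked by a section built from a global phase function, with estimates independent of the base point.

For us the middle term is the pair of Weyl functions of $-\partial^2+q$. Schematically,

$$0\to\{\text{remainders}\}\to\{\text{Weyl functions}\}\to\{\text{uniform symbols modulo order }-s\}\to0 .$$

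There are four steps.

1. We construct the symbol, which is the derivative of a global phase function.
2. We lift it to the true Weyl functions, uniformly in $x$ and close to the spectrum.
3. We measure the remainder by a reflection coefficient, and show that the flow changes it only slowly.
4. We recover the symbol, and hence $q$, from the reflection coefficient.

Several ingredients are known. The formal calculus is that of Gelfand and Dickey [GD]. The trace formula is a smoothed version of those of Craig [Cr] and Gesztesy and Simon [GS]. The invariance of the modulus of the reflection coefficient at real energies appears in Rybkin [Ry]. The use of complex energies approaching the spectrum is Kotani's [Ko]. The hyperbolic geometry of Weyl functions is used in [BP] and [Re]. The new point is the inequality of Proposition 4.2. Its right side involves the Weyl functions only through spectral densities, so it can be integrated over the energy whatever the spectral type.

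Sections 2 to 5 carry out the four steps for the KdV hierarchy. Section 6 does so for the Schrödinger equation. Section 7 derives uniqueness, existence and continuity.

## 2. Uniform Symbols and the KdV Hierarchy

Put $\|q\|_s=\max_{l\le s}\sup_x|q^{(l)}(x)|$. Let $\mathcal B$ be the Fréchet space of real functions with all these norms finite, and let $\mathcal B_{\mathbb C}$ be its complexification. A *$\mathcal B$-solution* on an interval $I\ni0$ is a smooth solution whose derivatives of all orders are bounded on $\mathbb R\times I'$ for each compact $I'\subset I$. A prime on a function denotes $\partial_x$.

Give $q^{(l)}$ the weight $l+2$. A differential polynomial of weight $w$ contains only derivatives of order $\le w-2$. Its nonlinear terms contain only derivatives of order $\le w-4$.

Write $z=k^2$. The Riccati equation

$$m'+m^2=q-z\tag{2.1}$$

has the formal solution

$$\mu(k)=ik+\sum_{j\ge1}\frac{\mu_j}{(2ik)^j},\qquad \mu_1=q,\qquad\mu_{j+1}=-\mu_j'-\sum_{a+b=j}\mu_a\mu_b .$$

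Here $\mu_j=(-1)^{j-1}q^{(j-1)}+\dots$ is a real differential polynomial of weight $j+1$. Let $\mu^{[s]}$ be the series cut off after $j=s$, so that $\mu^{[0]}=ik$. The phase $\int^x\mu^{[s]}$ may differ from $ikx$ by an unbounded function, but its derivative is a uniform symbol.

**Lemma 2.1.** *Let $\|q\|_s\le A$ and $|k|\ge1$. With $C=C(s,A)$,*

$$|\mu^{[s]}-ik|\le C|k|^{-1},\qquad|\partial_k\mu^{[s]}|\le C,\qquad|(\mu^{[s]})'+(\mu^{[s]})^2-q+z|\le C|k|^{-s}.$$

*Moreover $\overline{\mu^{[s]}(-k)}=\mu^{[s]}(\bar k)$.*

**Proof.** In the third expression the recursion cancels the powers $k^{-j}$ with $j<s$. The remaining coefficients involve at most $s$ derivatives of $q$. The other claims are read off from the series. □

Define formal series in $z^{-1}$ by

$$G=\frac{2ik}{\mu(k)-\mu(-k)}=\sum_{j\ge0}\gamma_jz^{-j},\qquad\log G=\sum_{j\ge1}f_jz^{-j}.$$

Then $\gamma_0=1$, $\gamma_1=q/2$, and $\gamma_j,f_j$ have weight $2j$. Further,

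$$f_j=-2(-4)^{-j}q^{(2j-2)}+\text{nonlinear terms}.\tag{2.2}$$

From (2.1) one obtains

$$G\,\mu(\pm k)-\tfrac12G'=\pm ik,\qquad G'''=4(q-z)G'+2q'G.\tag{2.3}$$

**Lemma 2.2.** *For each $J\ge1$ there is $C_J\ge1$ with the following property. If $q\in\mathcal B$ and $\|f_j\|_0\le S^j$ for $1\le j\le J$, then $\|q^{(l)}\|_0\le(C_JS)^{(l+2)/2}$ for $l\le2J-2$.*

**Proof.** Use induction on $J$. Formula (2.2) bounds $q^{(2J-2)}$ by $f_J$ and by derivatives of order $\le2J-4$. Landau's inequality $\|\varphi'\|_0^2\le4\|\varphi\|_0\|\varphi''\|_0$ then bounds $q^{(2J-3)}$. □

For $n\ge1$, the $n$-th equation of the hierarchy is

$$q_t=2\cdot4^n\gamma_{n+1}'.\tag{$\mathrm{KdV}_n$}$$

The case $n=1$ is KdV. Put

$$b=4^n\sum_{j=0}^n\gamma_jz^{n-j},\qquad c=(q-z)b-\tfrac12b''.$$

By (2.3), the equation $(\mathrm{KdV}_n)$ reads $q_t=2(q-z)b'+q'b-\frac12b'''$. This is the compatibility condition of

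$$\Psi_x=\begin{pmatrix}0&1\\q-z&0\end{pmatrix}\Psi,\qquad\Psi_t=\begin{pmatrix}-b'/2&b\\c&b'/2\end{pmatrix}\Psi.\tag{2.4}$$

We quote the periodic theory.

**Theorem 2.3** ([MT]; see also [KP]). *For smooth periodic $q_0$, each $(\mathrm{KdV}_n)$ has a global smooth solution with the same period. These flows commute.* □

## 3. From Symbols to Weyl Functions

Let $q\in\mathcal B$, $z=\lambda+i\eta$ with $\eta>0$, and $k=\sqrt z$ in the first quadrant. A *Herglotz function* is a holomorphic self-map of the upper half plane $\mathbb H$.

The equation $-\psi''+q\psi=z\psi$ has solutions $\psi_\pm$, unique up to a factor, such that $\Psi_\pm=(\psi_\pm,\psi_\pm')^T$ is square integrable near $\pm\infty$. The Weyl functions $m_\pm=\psi_\pm'/\psi_\pm$ solve (2.1), and $m_+$ and $-m_-$ are Herglotz functions of $z$. Put

$$g=\frac1{m_--m_+},\qquad h=\frac{m_+m_-}{m_--m_+},\qquad r=\frac{|m_+-\overline{m_-}|}{|m_+-m_-|}.\tag{3.1}$$

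Then $g$ and $h$ are Herglotz functions, and $r<1$ is the modulus of the reflection coefficient. Since $|\cos\arg g|\le r$,

$$|\arg g-\pi/2|\le\tfrac\pi2\,r.\tag{3.2}$$

We have $r=d(m_+,\overline{m_-})$, where $d(w,v)=|w-v|/|w-\bar v|$ is the pseudohyperbolic metric on $\mathbb H$. This metric is $SL_2(\mathbb R)$-invariant and satisfies

$$1-d(w,v)^2=\frac{4\operatorname{Im}w\operatorname{Im}v}{|w-\bar v|^2},\qquad d(w,v)\le\frac{|w-v|}{2\sqrt{\operatorname{Im}w\operatorname{Im}v}}.$$

The next lemma lifts approximate solutions of (2.1) to exact ones.

**Lemma 3.1.** *Let $\nu$ be a bounded $C^1$ function on $\mathbb R$ with $\operatorname{Im}\nu>0$. Suppose that $\rho=\nu'+\nu^2-q+z$ satisfies $|\rho|\le\varepsilon\le\eta/2$. Then at every point*

$$d(m_+,\nu)\le\varepsilon/\eta,\qquad|m_+-\nu|\le2|\nu|\,\varepsilon/\eta .$$

*If instead $\operatorname{Im}\nu<0$, the same bounds hold for $d(\overline{m_-},\bar\nu)$ and $|m_--\nu|$.*

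**Proof.** Let $\varphi=\exp\int\nu$. Then

$$(|\varphi|^2\operatorname{Im}\nu)'=(\operatorname{Im}\rho-\eta)|\varphi|^2\le-\tfrac\eta2|\varphi|^2 .$$

Integrating this, and the corresponding identity for $\psi_+$, gives

$$\frac\eta2\int_x^\infty|\varphi|^2\le|\varphi(x)|^2\operatorname{Im}\nu(x),\qquad\eta\int_x^\infty|\psi_+|^2=|\psi_+(x)|^2\operatorname{Im}m_+(x).$$

The Wronskian $\psi_+\varphi\,(m_+-\nu)$ is integrable near $+\infty$ and has derivative $-\rho\psi_+\varphi$. By the Cauchy–Schwarz inequality,

$$|m_+-\nu|\le\sqrt2\,\frac\varepsilon\eta\sqrt{\operatorname{Im}m_+\operatorname{Im}\nu}.$$

This gives the first bound. For $y=|m_+-\nu|/|\nu|$ it gives $y^2\le2(\varepsilon/\eta)^2(1+y)$. Hence $y\le1$, and then $y\le2\varepsilon/\eta$. The statement for $m_-$ follows by the reflection $x\mapsto-x$. □

**Corollary 3.2.** *The following hold uniformly in $x$.*

**a.** *On every ray $\arg z=\mathrm{const}\in(0,\pi)$ and for every $s$, we have $m_\pm=\mu^{[s]}(\pm k)+O(|k|^{-s-1})$ as $z\to\infty$. This is uniform on bounded subsets of $\mathcal B$.*

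**b.** *If $M>0$ and $M\ge8\|q\|_0$, then $|g(iM)|\le M^{-1/2}$ and $|h(iM)|\le2M^{1/2}$.*

**c.** *If $\|q\|_s\le A$, there are $\lambda_0\ge1$ and $C$, depending only on $s$ and $A$, such that*

$$r(\lambda+i\eta)\le C\Big(\frac{\lambda^{-s/2}}\eta+\frac\eta\lambda\Big)\qquad(\lambda\ge\lambda_0,\ 0<\eta\le1).$$

**Proof.** For a., apply Lemmas 2.1 and 3.1 with $\nu=\mu^{[s]}(\pm k)$. For b., take $\nu=\pm ik$, which gives $|m_\pm\mp ik|\le|k|/4$.

For c., let $\varepsilon=C\lambda^{-s/2}$ be the bound from Lemma 2.1. Since $r<1$, we may assume $\varepsilon\le\eta/2$. For large $\lambda$, both $\mu^{[s]}(k)$ and $\mu^{[s]}(\bar k)$ have imaginary part at least $\sqrt\lambda/2$. They differ by at most $C|k-\bar k|\le C\eta/\sqrt\lambda$. By Lemma 3.1 they lie within $d$-distance $\varepsilon/\eta$ of $m_+$ and $\overline{m_-}$ respectively. The triangle inequality finishes the proof. □

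## 4. Transport of the Reflection Coefficient

Let $q$ be a $\mathcal B$-solution of $(\mathrm{KdV}_n)$ with initial value $q_0$. Let $Y(x,t,z)$ be the fundamental matrix of the second equation in (2.4), with $Y(x,0,z)=1$. It is entire in $z$, real for real $z$, and has determinant one.

**Lemma 4.1.**

**a.** *For $z\in\mathbb H$, the vectors $Y\Psi_\pm(\cdot,0)$ are the Weyl solutions at time $t$. Consequently*

$$\partial_tm_\pm=c+b'm_\pm-bm_\pm^2.$$

**b.** *For all $x$ and $t$, the function $g$ extends holomorphically across $(-\infty,-\|q_0\|_0)$ and is positive there.*

**Proof.** By compatibility, $Y$ carries solutions of the first equation in (2.4) at time $0$ to solutions at time $t$. It is bounded in $x$, so it preserves square integrability near $\pm\infty$. This proves a.

At time $0$, the $\Psi_\pm$ can be chosen holomorphic and linearly independent on $\mathbb C\setminus[-\|q_0\|_0,\infty)$, and real for real $z$. Their Wronskian $W$ does not depend on $t$. So $g=\psi_+\psi_-/W$ is holomorphic and real on the stated interval at all times. Being a Herglotz function, it is nondecreasing there. For $\lambda<-\|q(t)\|_0$ it is the diagonal of the Green function, hence positive. □

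For real $z$, the flow in a. consists of hyperbolic isometries and would preserve $r$. We estimate the defect for complex $z$.

**Proposition 4.2.** *Let $m_\pm(t)$ solve $\dot m=c+\beta m-bm^2$ with continuous complex coefficients, and let $\operatorname{Im}m_+>0>\operatorname{Im}m_-$. Define $g,h,r$ by (3.1). For $\sigma>0$ put*

$$D=|\operatorname{Im}c|+\sigma|\operatorname{Im}\beta|+\sigma^2|\operatorname{Im}b|.$$

*Then*

$$|r(t)-r(0)|\le2\,\Big|\int_0^tD\,\big(\operatorname{Im}g+\sigma^{-2}\operatorname{Im}h\big)\,dt'\Big|.$$

**Proof.** Write $w=m_+$, $v=\overline{m_-}$ and $\tau=1-r^2$. For either solution $m$,

$$\partial_t\log|\operatorname{Im}m|=\operatorname{Re}\beta-2\operatorname{Re}b\operatorname{Re}m+2\operatorname{Im}b\operatorname{Im}m+\Theta(m),$$

where

$$\Theta(m)=\frac{\operatorname{Im}c+\operatorname{Im}\beta\operatorname{Re}m-\operatorname{Im}b\,|m|^2}{\operatorname{Im}m}.$$

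Also $\partial_t\log|m_+-m_-|^2=2\operatorname{Re}\big(\beta-b(m_++m_-)\big)$. Subtracting, we find

$$\partial_t\log\tau=\Theta(w)-\Theta(v).\tag{4.1}$$

Consider on $\mathbb H$ the functions

$$p_0(w)=\frac1{\operatorname{Im}w},\qquad p_1(w)=\frac{|w|^2}{\operatorname{Im}w},\qquad p_\pm(w)=\frac{|w\pm\sigma|^2}{\operatorname{Im}w}.$$

Each has the form $1/\operatorname{Im}(\gamma w)$ with $\gamma\in SL_2(\mathbb R)$. Since $|\operatorname{Im}w-\operatorname{Im}v|\le d(w,v)(\operatorname{Im}w+\operatorname{Im}v)$ and $d$ is invariant, each satisfies

$$|p(w)-p(v)|\le r\,\big(p(w)+p(v)\big).$$

We have

$$\Theta=p_0\operatorname{Im}c+\frac{p_+-p_-}{4\sigma}\operatorname{Im}\beta-p_1\operatorname{Im}b,\qquad p_++p_-=2p_1+2\sigma^2p_0 .$$

Therefore

$$|\Theta(w)-\Theta(v)|\le rD\,\big[p_0(w)+p_0(v)+\sigma^{-2}(p_1(w)+p_1(v))\big].$$

Next,

$$\tau\,\big(p_0(w)+p_0(v)\big)=\frac{4(\operatorname{Im}w+\operatorname{Im}v)}{|w-\bar v|^2}=4\operatorname{Im}g .$$

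The substitution $m\mapsto-1/m$ turns this into $\tau\,(p_1(w)+p_1(v))=4\operatorname{Im}h$. So (4.1) yields

$$|\partial_tr^2|\le4rD\,(\operatorname{Im}g+\sigma^{-2}\operatorname{Im}h).$$

Integrate the resulting bound for $\partial_t\sqrt{r^2+\delta}$ and let $\delta\to0$. □

Near the spectrum, $\operatorname{Im}g$ can be of size $1/\eta$. Its integral over the energy is nevertheless bounded independently of $\eta$.

**Lemma 4.3.** *If $H$ is a Herglotz function and $0<\eta\le M$, then, with an absolute constant $C$,*

$$\int_{-2M}^{2M}\operatorname{Im}H(\lambda+i\eta)\,d\lambda\le CM\operatorname{Im}H(iM).$$

**Proof.** Write $\operatorname{Im}H(\lambda+i\eta)=a\eta+\int\frac{\eta\,d\varpi(y)}{(\lambda-y)^2+\eta^2}$ with $a\ge0$ and $\varpi\ge0$. The integral of the kernel over $|\lambda|\le2M$ is at most $CM^2/(y^2+M^2)$. □

## 5. Moments and the A Priori Estimate

**Lemma 5.1.** *Let $F$ be holomorphic on $\mathbb H$ with $|\operatorname{Im}F|\le\pi$, and suppose that*

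$$F(iy)=\sum_{j=1}^Jf_j(iy)^{-j}+o(y^{-J})\qquad(y\to\infty).$$

*Let $\Lambda\ge1$. Suppose that for each $N\in\{\Lambda,2\Lambda,4\Lambda,\dots\}$ there is $\eta_N>0$ with*

$$\eta_N+\int_{N/2\le|\lambda|\le2N}|\operatorname{Im}F(\lambda+i\eta_N)|\,d\lambda\le e_N,$$

*where $\sum_Ne_NN^{J-1}<\infty$. Then, with $C=C(J)$,*

$$|f_j|\le2\Lambda^j+C\sum_Ne_NN^{j-1}\qquad(1\le j\le J).$$

**Proof.** Let $U$ be the boundary function of $\operatorname{Im}F$ and let $P_\eta$ be the Poisson kernel, so that $\operatorname{Im}F(\cdot+i\eta)=P_\eta*U$. Let $\varphi\in C^2$ be supported in $\frac12\le|\lambda|\le2$. Then

$$\|\varphi(\cdot+y)+\varphi(\cdot-y)-2\varphi\|_{L^1}\le C\|\varphi\|_{C^2}\min(y^2,1).$$

Since $P_\delta(y)\le\delta/y^2$, it follows that $\|P_\delta*\varphi-\varphi\|_{L^1}\le C\delta\|\varphi\|_{C^2}$. Taking $\delta=\eta_N/N$ and rescaling, we obtain

$$\Big|\int\varphi(\lambda/N)\,U(\lambda)\,d\lambda\Big|\le C\|\varphi\|_{C^2}\,e_N.\tag{5.1}$$

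Choose a smooth partition of unity $1=\chi_0+\sum_N\chi_N$. Here $0\le\chi_0\le1$ is supported in $[-\Lambda,\Lambda]$, and $\chi_N=\chi(\cdot/N)$ for a fixed $\chi$ supported in $\frac12\le|\lambda|\le2$. Insert it into

$$F(z)=\mathrm{const}+\frac1\pi\int\Big(\frac1{\lambda-z}-\frac\lambda{1+\lambda^2}\Big)U(\lambda)\,d\lambda .$$

By (5.1), the terms containing $\lambda/(1+\lambda^2)$ form a convergent series, which we absorb into the constant. In the other terms we expand

$$\frac1{\lambda-z}=-\sum_{j=1}^J\lambda^{j-1}z^{-j}+z^{-J}\frac{\lambda^J}{\lambda-z}.$$

For $z=iy$, (5.1) bounds the total contribution of the last summand by

$$y^{-J}\,O\Big(y^{-1}+\sum_Ne_NN^{J-1}\frac N{N+y}\Big)=o(y^{-J}).$$

Comparing coefficients gives

$$f_j=-\frac1\pi\int\chi_0\lambda^{j-1}U\,d\lambda-\frac1\pi\sum_N\int\chi_N\lambda^{j-1}U\,d\lambda .$$

The first term is at most $2\Lambda^j$ in modulus, and (5.1) bounds the others. □

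We now join the four steps.

**Theorem 5.2.** *Let $J\ge n\ge1$, $s\ge4J+2n$ and $A>0$. There is $C=C(n,J,s,A)$ such that every $\mathcal B$-solution of $(\mathrm{KdV}_n)$ on $[-T,T]$, $T\ge1$, with $\|q_0\|_s\le A$ satisfies*

$$\|\partial_x^lq(t)\|_0\le C\,T^{(l+2)/(s-2n+1)}\qquad(|t|\le T,\ l\le2J-2).$$

**Proof.** Put

$$Q=\max_{l\le2J-2}\ \sup_{|t|\le T}\|\partial_x^lq(t)\|_0^{2/(l+2)},\qquad\Lambda=\frac Q{4C_J},\qquad\alpha=\frac{s-2n+1}4>J,$$

with $C_J$ from Lemma 2.2. The number $Q$ is finite, and we must show that $Q^\alpha\le CT^{1/2}$. We may assume $\Lambda\ge2\lambda_0+4A$, with $\lambda_0$ from Corollary 3.2.c, since otherwise $Q\le C$. Below, $C$ depends only on $n,J,s,A$.

Fix $x$, and let $N\ge\Lambda$, $\lambda\in[N/2,2N]$ and $0<\eta\le1$. The coefficients of $z^a$ in $b,b',c$ have the weights $2(n-a)$, $2(n-a)+1$, $2(n-a)+2$. For $a\ge1$, each such weight $w$ is at most $2J$. The coefficient is therefore bounded by $CQ^{w/2}\le CN^{w/2}$. All coefficients are real, and $|\operatorname{Im}z^a|\le C\eta N^{a-1}$. Thus, in Proposition 4.2 with $\beta=b'$ and $\sigma=\sqrt N$,

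$$D\le C\eta N^n .$$

Take $M=32C_JN$, so that $M\ge8Q\ge8\|q(t)\|_0$. Lemma 4.3 and Corollary 3.2.b give, at all times in $[-T,T]$,

$$\int_{N/2}^{2N}\big(\operatorname{Im}g+N^{-1}\operatorname{Im}h\big)(\lambda+i\eta)\,d\lambda\le CN^{1/2}.$$

Integrate the inequality of Proposition 4.2 over $\lambda$, and use Corollary 3.2.c at time $0$. For $|t|\le T$ we get

$$\int_{N/2}^{2N}r(x,t,\lambda+i\eta)\,d\lambda\le C\Big(\frac{N^{1-s/2}}\eta+T\eta N^{n+1/2}\Big).\tag{5.2}$$

Now let $F=\log(-2ikg)$, with the branch for which $\operatorname{Im}F=\arg g-\frac\pi2+\arg k$. Then $|\operatorname{Im}F|\le\pi$. By Corollary 3.2.a, $F$ has the asymptotic expansion $\sum f_j(x,t)z^{-j}$ on the imaginary axis.

For $\lambda\in[N/2,2N]$, (3.2) gives $|\operatorname{Im}F|\le\frac\pi2r+\eta/\lambda$. By Lemma 4.1.b, the boundary values of $\operatorname{Im}F$ vanish on $(-\infty,-A)$. Since $N\ge4A$, the Poisson formula gives $|\operatorname{Im}F(\lambda+i\eta)|\le4\eta/N$ for $\lambda\in[-2N,-N/2]$.

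Choose $\eta_N=T^{-1/2}N^{(1-2n-s)/4}\le1$, which balances the two terms in (5.2). Then Lemma 5.1 applies with $e_N=CT^{1/2}N^{1-\alpha}$. As $\alpha>J$, it yields

$$|f_j(x,t)|\le\Lambda^j\big(2+C_*T^{1/2}\Lambda^{-\alpha}\big)\qquad(1\le j\le J),$$

with $C_*=C_*(n,J,s,A)$, for all $x$ and all $|t|\le T$.

Suppose that $C_*T^{1/2}\Lambda^{-\alpha}\le1$. Then $|f_j|\le(3\Lambda)^j$, and Lemma 2.2 gives $Q\le3C_J\Lambda=\frac34Q$. This is impossible. Hence $\Lambda^\alpha<C_*T^{1/2}$. □

## 6. The Defocusing Cubic Schrödinger Equation

The equation

$$iu_t=-u_{xx}+2|u|^2u\tag{NLS}$$

is the compatibility condition of

$$\Psi_x=\begin{pmatrix}-iz&u\\\bar u&iz\end{pmatrix}\Psi,\qquad\Psi_t=\begin{pmatrix}-2iz^2-i|u|^2&2zu+iu'\\2z\bar u-i\bar u'&2iz^2+i|u|^2\end{pmatrix}\Psi.\tag{6.1}$$

Let $u\in\mathcal B_{\mathbb C}$ and $\eta=\operatorname{Im}z>0$. Solutions $\Psi=(\psi_1,\psi_2)^T$ of the first equation satisfy $(|\psi_2|^2-|\psi_1|^2)'=-2\eta|\Psi|^2$. Let $\Psi_\pm$ be the solutions which are square integrable near $\pm\infty$. Put $\omega_+=\psi_1/\psi_2$ for $\Psi_+$, and $\omega_-=\psi_2/\psi_1$ for $\Psi_-$. These are holomorphic in $z$, take values in the unit disc, and solve

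$$\omega_+'=u-2iz\omega_+-\bar u\omega_+^2,\qquad\omega_-'=\bar u+2iz\omega_--u\omega_-^2.\tag{6.2}$$

In the coordinates $(\psi_1+\psi_2,\ i(\psi_2-\psi_1))$, the matrices in (6.1) become polynomials in $z$ with real coefficients. Let $m_\pm$ be the ratio of the second coordinate of $\Psi_\pm$ to the first. Then $m_+$ and $-m_-$ are Herglotz functions, and (3.1) becomes

$$g=\frac i2\,\frac{(1+\omega_+)(1+\omega_-)}{1-\omega_+\omega_-},\qquad h=\frac i2\,\frac{(1-\omega_+)(1-\omega_-)}{1-\omega_+\omega_-},\qquad r=\frac{|\omega_+-\overline{\omega_-}|}{|1-\omega_+\omega_-|}.$$

**Lemma 6.1.** *Let $\nu\in C^1$ satisfy $|\nu|\le\frac12$ and solve the equation for $\omega_\pm$ in (6.2) up to an error $\rho$ with $|\rho|\le\varepsilon\le\eta$. Then $|\omega_\pm-\nu|\le\varepsilon/\eta$.*

**Proof.** Consider $\omega_+$. Let $\varphi\ne0$ solve $\varphi'=(iz+\bar u\nu)\varphi$, and put $\Phi=(\nu\varphi,\varphi)^T$. This vector solves the first equation in (6.1) with the extra term $(\rho\varphi,0)^T$. Hence $(|\Phi_2|^2-|\Phi_1|^2)'\le-\eta|\Phi|^2$, and so

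$$\eta\int_x^\infty|\Phi|^2\le|\varphi(x)|^2,\qquad2\eta\int_x^\infty|\Psi_+|^2\le|\psi_2(x)|^2 .$$

The function $\det(\Psi_+,\Phi)=\psi_2\varphi(\omega_+-\nu)$ is integrable near $+\infty$ and has derivative $-\rho\psi_2\varphi$. The Cauchy–Schwarz inequality gives the claim. For $\omega_-$, replace $u(x)$ by $-\bar u(-x)$. □

**Theorem 6.2.** *Let $J\ge1$, $s\ge2J+2$ and $A>0$. There is $C=C(J,s,A)$ such that every $\mathcal B$-solution of (NLS) on $[-T,T]$, $T\ge1$, with $\|u_0\|_s\le A$ satisfies*

$$\|\partial_x^lu(t)\|_0\le C\,T^{(l+1)/(s-1)}\qquad(|t|\le T,\ l\le J-1).$$

**Proof.** *The symbol.* The first equation in (6.2) has the formal solution

$$\nu(z)=\sum_{j\ge1}\nu_j(2iz)^{-j},\qquad\nu_1=u,\qquad\nu_{j+1}=-\nu_j'-\bar u\sum_{a+b=j}\nu_a\nu_b .$$

The second has the formal solution $\nu^*(z)=\overline{\nu(\bar z)}$. Cutting off after $j=s$ leaves an error $O(|z|^{-s})$ which involves at most $s$ derivatives of $u$.

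Let $F=\log(-2ig)$. By (3.2), $|\operatorname{Im}F|\le\frac\pi2r$. By Lemma 6.1, on the imaginary axis

$$F\sim\log\frac{(1+\nu)(1+\nu^*)}{1-\nu\nu^*}=\sum_{j\ge1}f_jz^{-j}.$$

Give $u^{(l)}$ and its conjugate the weight $l+1$. Then $f_j$ has weight $j$. It equals $2\operatorname{Re}\big((-1)^{j-1}(2i)^{-j}u^{(j-1)}\big)$ plus terms containing only lower derivatives. Induction therefore gives a constant $C_J\ge1$ with the following property: if $|f_j|\le S^j$ for $j\le J$ and for all the functions $e^{i\theta}u$, $\theta\in\mathbb R$, then $\|u^{(l)}\|_0\le(C_JS)^{l+1}$ for $l\le J-1$.

*The lift.* At time $0$, Lemma 6.1 with the truncated series gives

$$r(\lambda+i\eta)\le C\big(|\lambda|^{-s}\eta^{-1}+\eta\lambda^{-2}\big)\qquad(|\lambda|\ge\lambda_0,\ 0<\eta\le1),$$

where $\lambda_0\ge1$ and $C$ depend only on $s$ and $A$. At any time, Lemma 6.1 with $\nu=0$ gives $|\omega_\pm(iM)|\le\frac14$ for $M\ge4\|u\|_0$. Hence $|g(iM)|+|h(iM)|\le C$ for such $M$.

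*Transport.* Put

$$Q=\max_{l\le J-1}\sup_{|t|\le T}\|\partial_x^lu(t)\|_0^{1/(l+1)},\qquad\Lambda=\frac Q{4C_J},\qquad\alpha=\frac{s-1}2>J .$$

We may assume $\Lambda\ge2\lambda_0$. The time propagator in (6.1) is bounded in $x$. As in Lemma 4.1.a, the functions $m_\pm$ therefore solve the associated Riccati equation in $t$. Its coefficients depend on $z$ only through $z^2$, $z\operatorname{Re}u$ and $z\operatorname{Im}u$. For $N\ge\Lambda$, $|\lambda|\le2N$ and $\sigma=1$, this gives $D\le C\eta N$. Proposition 4.2 and Lemma 4.3, with $M=16C_JN$, yield

$$\int_{N/2\le|\lambda|\le2N}r(x,t,\lambda+i\eta)\,d\lambda\le C\big(N^{1-s}\eta^{-1}+T\eta N^2\big).$$

*Moments.* Take $\eta_N=T^{-1/2}N^{-(s+1)/2}$. Lemma 5.1 applies with $e_N=CT^{1/2}N^{1-\alpha}$ and gives $|f_j|\le\Lambda^j(2+C_*T^{1/2}\Lambda^{-\alpha})$ for $j\le J$. This holds for every $e^{i\theta}u$, since these are solutions with the same $Q$. If $C_*T^{1/2}\Lambda^{-\alpha}\le1$, we obtain the contradiction $Q\le\frac34Q$. Hence $Q\le CT^{1/(s-1)}$. □

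## 7. Global Flows on the Space of Bounded Smooth Functions

We begin with uniqueness. For $n=1$ the next statement follows from [CKV]. The proof below covers all $n$, and adapts the entire function argument familiar from the Borg–Marchenko theorem.

**Proposition 7.1.** *Two $\mathcal B$-solutions $q_1,q_2$ of $(\mathrm{KdV}_n)$ with the same initial value coincide.*

**Proof.** Fix $x$ and $t$. Let $Y_1,Y_2$ be the two time propagators at $x$, and put $Z=Y_1Y_2^{-1}$. This matrix is entire of order at most $n+1$, and it is real for real $z$.

For $z\in\mathbb H$ and $a=1,2$, let $V_a(t)$ be the matrix with columns $(1,m_{a,\pm}(x,t))^T$. By Lemma 4.1.a,

$$Y_aV_a(0)=V_a(t)\operatorname{diag}(e^{\theta_{a,+}},e^{\theta_{a,-}}),\qquad\theta_{a,\pm}=\int_0^t\big(b_am_{a,\pm}-\tfrac12b_a'\big)\,dt'.$$

As formal series, $b=4^nz^nG+O(z^{-1})$. So (2.3) and Corollary 3.2.a show that, on every ray in $\mathbb H$,

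$$\theta_{a,\pm}=\pm4^nikz^nt+O(|k|^{-1}).$$

The leading term does not depend on $a$. Since $V_1(0)=V_2(0)$, we get $Z=V_1(t)EV_2(t)^{-1}$ with a diagonal matrix $E=1+O(|k|^{-1})$.

With $K=\operatorname{diag}(1,k)$ we have

$$K^{-1}V_a(t)=\begin{pmatrix}1&1\\i&-i\end{pmatrix}+O(|k|^{-2}).$$

Hence $K^{-1}ZK=1+O(|k|^{-1})$. So on every nonreal ray the diagonal entries of $Z$ tend to $1$, the entry $Z_{12}$ tends to $0$, and $Z_{21}$ is bounded.

Finitely many such rays cut the plane into sectors of opening less than $\pi/(n+2)$. By the Phragmén–Lindelöf and Liouville theorems, $Z$ is constant, lower triangular and unipotent. Therefore $m_{1,+}=m_{2,+}+Z_{21}$ at $(x,t)$. Now compare the expansions $m_{a,+}=ik+q_a/(2ik)+O(|k|^{-2})$. They give $Z_{21}=0$ and $q_1(x,t)=q_2(x,t)$. □

**Proposition 7.2.** *Two $\mathcal B$-solutions of (NLS) with the same initial value coincide.*

**Proof.** Let $w$ be their difference. For $R\ge1$ put $\varphi=\exp(-\sqrt{1+x^2}/R)$ and $E(t)=\int|w|^2\varphi$. Then $|\varphi'|\le\varphi/R$ and $\int\varphi\le2R$. On a compact time interval, integration by parts gives

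$$\int|w'|^2\varphi\le\int|w|\,(|w''|+|w'|)\,\varphi\le C(RE)^{1/2}.$$

The equation then gives

$$|\dot E|\le CE+\frac2R\int|w||w'|\varphi\le CE+CR^{-3/4}E^{3/4}.$$

Since $E(0)=0$, it follows that $E\le CR^{-3}$. Let $R\to\infty$. □

We can now prove the main result.

**Theorem 7.3.** *Consider $(\mathrm{KdV}_n)$, $n\ge1$, on $\mathcal B$, or (NLS) on $\mathcal B_{\mathbb C}$. Denote the unknown by $q$ in both cases.*

1. *Every initial value $q_0$ has a unique $\mathcal B$-solution, defined for all $t\in\mathbb R$.*
2. *For every $l\ge0$ and $\varepsilon>0$ there is an $s$ such that*
$$\|q(t)\|_l\le C(1+|t|)^\varepsilon\qquad(t\in\mathbb R),$$
*where $C$ depends only on the equation, on $l$ and $\varepsilon$, and on a bound for $\|q_0\|_s$.*
3. *The solution maps form a jointly continuous one-parameter group of homeomorphisms of the phase space. The flows of the KdV hierarchy commute.*
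4. *If $q_0$ is almost periodic in the sense of Bohr, then so is $q(t)$ for every $t$, with the same frequency module.*

**Proof.** Cut $q_0$ off by a bump function $\chi(x/p)$ which equals one for $|x|\le p$ and is supported in $|x|<2p$. Extend the result with period $4p$. The functions $q_0^p$ so obtained satisfy $\|q_0^p\|_s\le C_s\|q_0\|_s$ for $p\ge1$, and they converge locally to $q_0$.

They have global smooth periodic solutions. For the hierarchy this is Theorem 2.3, and for (NLS) it is classical [Bo]. By Theorems 5.2 and 6.2, all space derivatives are bounded on every strip $|t|\le T$, independently of $p$. The equation then bounds the time derivatives. By the Arzelà–Ascoli theorem, a subsequence converges locally, with all derivatives, to a global $\mathcal B$-solution. Propositions 7.1 and 7.2 complete the proof of 1. Statement 2 follows from Theorems 5.2 and 6.2 with $J$ and $s$ large.

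The same compactness argument, together with uniqueness, proves:

$(*)$ If a bounded sequence of initial values converges locally uniformly, then the solutions converge locally uniformly on $\mathbb R^2$, with all derivatives, to the solution for the limit.

Applied to the $q_0^p$, this carries the commutativity in Theorem 2.3 over to $\mathcal B$. The group property follows from uniqueness.

Next let $q_0^p$ and $\tilde q_0^p$ be any two bounded sequences in the phase space with $\|q_0^p-\tilde q_0^p\|_0\to0$. We claim that

$$\sup_{|t|\le T}\|q^p(t)-\tilde q^p(t)\|_l\to0\qquad\text{for all }l,T.\tag{7.1}$$

Otherwise, along a subsequence, some derivative of the difference stays away from zero at points $(x_p,t_p)$ with $|t_p|\le T$. Translate so that $x_p=0$. Along a further subsequence, both sequences of initial values converge locally to the same limit. This contradicts $(*)$. Since convergent sequences are bounded, (7.1) and the bounds on the time derivatives prove 3.

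Finally, (7.1) shows that if translates $q_0(\cdot+a_p)$ converge uniformly, then so do the translates $q(\cdot+a_p,t)$. By the criteria of Bochner and Favard, $q(t)$ is almost periodic and its frequency module is contained in that of $q_0$. Running the flow backwards gives equality. □

**Remarks.**

1. Finitely many derivatives suffice. Let $n=1$ and $q_0\in W^{10,\infty}(\mathbb R)$. Mollify $q_0$ and apply Theorem 5.2 with $J=2$ and $s=10$. The solutions are bounded in $W^{2,\infty}$ on every strip, so a subsequence converges locally uniformly to a global distributional solution of KdV. It satisfies $\|q(t)\|_0\le C(1+|t|)^{2/9}$. By the uniqueness theorem of [CKV], it is the only solution with this initial value that is bounded on strips. We do not claim that these exponents are optimal.

2. Theorem 7.3 applies to every quasi-periodic function $V(\omega x)$ with $V\in C^\infty(\mathbb T^d)$. There is no restriction on the size of $V$ and no arithmetic condition on $\omega$. The theorem says nothing about almost periodicity in time, which is a separate part of Deift's problem.

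3. Self-adjointness of the Lax operator enters through the Herglotz property of $g$ and $h$. The argument therefore does not cover the focusing Schrödinger equation.
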